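\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\capa}{cap}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title{Succinct Non-Adaptive Dictionaries and\\ Optimal Hashing in the Word-RAM}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the number of non-adaptive cell probes that a static dictionary needs, for every space budget down to $O(1)$ words above the information-theoretic minimum. If $s_0$ words is that minimum for $n$ key-value pairs from $[u]\times[u]$, then the optimal number of probes with $s$ words is $\Theta(\min\{n,\ \lg u,\ 1+\lg(u/n)/\lg(s/s_0)\})$. This strengthens both the upper bound and the dictionary lower bound of Larsen, Pagh, Persiano, Pitassi, Yeo and Zamir.

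We also construct the expanders that their dictionary needs. Using a fixed table of $O(s)$ words, we evaluate an optimal expander in optimal time in the word-RAM. Using no table, we obtain explicit graphs of degree $(\lg n)^{o(1)}$ for $u=n^{O(1)}$ and $s=n^{1+\eps}$. The first construction yields $n$-wise independent hashing in the word-RAM that matches Siegel's lower bound along the entire time-space tradeoff.
\end{abstract}

\section{Introduction}
A static dictionary stores $n$ pairs $(x_i,y_i)\in[u]\times[u]$ with distinct keys $x_i$, where $[u]=\{0,\dots,u-1\}$. Given a query $x$, it returns the value stored with $x$, or \textit{Nil} if there is none. Any dictionary needs
\[
\OPT=\lg\binom un+n\lg u
\]
bits. Perfect hashing~\cite{FKS} answers queries in constant time with $O(\OPT)$ bits, and succinct dictionaries reduce the space to $\OPT$ plus a small redundancy~\cite{Yu,HLYZZ}. These solutions all use the contents of one memory cell to decide which cell to read next.

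\subsection{Adaptivity and Space}
We call a data structure \emph{non-adaptive} if the addresses it reads are a function of the query alone. We ask how close to $\OPT$ such a dictionary can get, and how quickly its addresses can be computed.

\head{The Cell Probe Model.}
In Yao's model~\cite{Yao}, the memory has $s$ cells of $w$ bits, and a query is charged only for the number $t$ of cells it reads. We assume $u\ge 2n$ and $w=\Theta(\lg u)$, and write $s_0=\OPT/w$. Since $n\lg u\le\OPT\le2n\lg u$, we have $s_0=\Theta(n)$. The word-RAM also charges for computation. We give it unit-cost arithmetic on words, including multiplication and division.

\head{Previous Work.}
Non-adaptive membership with one-bit cells has been studied since Buhrman et al.~\cite{BMRV}; see~\cite{GR,BKST} for later bounds. Locally decodable source codes~\cite{MCW,PC} treat related questions for random inputs.

Our starting point is the work of Larsen et al.~\cite{LPPPYZ}. They place each pair in its own cell using a matching in an expander, and obtain $t=O(\lg(u/n)/\lg(s/n))$ with $s\ge 2n$ such cells. This takes at least $2\,\OPT$ bits. They also prove
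\[
t=\Omega\left(\min\left\{\frac{n\lg(u/n)}{w},\ \frac{\lg(u/n)}{\lg(sw/(n\lg(u/n)))}\right\}\right),
\]
after padding the memory so that the denominator is at least a constant. These bounds do not say what happens as $s$ approaches $s_0$, and they leave a gap when $u=n^{1+o(1)}$.

Their expander is not explicit, and they leave a word-RAM implementation open. The explicit expanders of Guruswami, Umans and Vadhan~\cite{GUV} have polylogarithmic degree. The best explicit bound we know for the weaker expansion needed here is degree $\widetilde O(\lg^2u)$ with $s=O(n)$, reported by Bauwens and Zimand~\cite{BZ}.

\head{Our Contribution.}
Our main result is a dictionary that wastes only a constant number of words.

\begin{theorem}\label{thm:upper}
There is a constant $C$ such that for every $s\ge s_0+C$, there is a non-adaptive cell probe dictionary with $s$ cells and
\[
t=O\left(\min\left\{n,\ \lg u,\ 1+\frac{\lg(u/n)}{\lg(s/s_0)}\right\}\right).
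\]
\end{theorem}

This is optimal for all choices of $n$, $u$ and $s$.

\begin{theorem}\label{thm:lower}
Every non-adaptive cell probe dictionary with $s\ge s_0+1$ cells has
\[
t=\Omega\left(\min\left\{n,\ \lg u,\ 1+\frac{\lg(u/n)}{\lg(s/s_0)}\right\}\right).
\]
\end{theorem}

For $u=n^{1+\Omega(1)}$, the $O(\lg u)$ probes that~\cite{LPPPYZ} uses with linear space thus suffice with $\OPT+O(\lg u)$ bits. For $u=O(n)$ and $\eps\le1$, space $(1+\eps)\OPT+O(\lg u)$ costs $\Theta(\min\{1/\eps,\lg u\})$ probes, where the earlier lower bound gives only a constant.

Like the dictionary of~\cite{LPPPYZ}, Theorem~\ref{thm:upper} treats computation as free. Our next two results account for it.

\begin{theorem}\label{thm:ram}
For $2n\le s\le u$, there is a word-RAM dictionary with $O(s)$ words and worst-case query time $O(\lg(u/n)/\lg(s/n))$, in which the addresses read depend only on the query. Its memory includes a fixed table that is the same for all inputs. A valid table can be sampled with probability $1-1/s$ in expected time $O(s)+\poly(\lg u)$.
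\end{theorem}

All input-dependent cells in Theorem~\ref{thm:ram} are read in one round, but the lookups in the fixed table depend on each other. To avoid this we need an \emph{explicit} graph, one whose neighbor function is computable in deterministic $\poly(\lg u)$ time without tables. We do not reach the optimal degree with an explicit graph. For polynomial universes, however, we get below every fixed power of $\lg n$.

\begin{theorem}\label{thm:explicit}
Fix $c\ge1$ and $\eps>0$. For all large $n$ and $u\le n^c$, there is a non-adaptive dictionary with $n^{1+\eps}$ cells and
\[
t=2^{O(\sqrt{\lg\lg n\,\lg\lg\lg n})}=(\lg n)^{o(1)}
\]
probes, whose addresses are computed from the query in deterministic $\poly(\lg u)$ time without tables.
\end{theorem}

\subsection{Hash Functions with High Independence}
A random function is $n$-wise independent if its values on any $n$ distinct keys are independent and uniform. Siegel~\cite{Siegel} showed that evaluating such a function from $s$ words takes $\Omega(\min\{n,\lg(u/n)/\lg(s/n)\})$ probes, even adaptively. Larsen et al.~\cite{LPPPYZ} match this when computation is free.

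In the word-RAM, the closest result is due to Christiani, Pagh and Thorup~\cite{CPT}, who improved on~\cite{Siegel,Thorup}. They obtain time $O(c\lg c)$ with space $O(cnu^{1/c})$, provided $n=u^{O(1/c)}$. They state the goal of time $O(c)$ with space $n(u/n)^{1/c}$.

\head{Our Contribution.}
We reach that goal, up to constant factors, for all parameters.

\begin{theorem}\label{thm:hash}
Let $2n\le s\le u$ and let $p\ge u$ be prime. There is an $n$-wise independent family of functions $h:[u]\to\F_p$ with evaluation time $O(\min\{n,\lg(u/n)/\lg(s/n)\})$ in the word-RAM with $w=\Theta(\lg p)$. The descriptions of the family and of $h$ together take $O(s)$ words. Such a family can be sampled with probability $1-2/s$ in expected time $O(s)+\poly(\lg p)$.
\end{theorem}

As in~\cite{CPT}, the failure probability concerns only the one-time choice of the family. After a successful choice, independence is exact on every set of $n$ keys. Unlike~\cite{CPT}, we use multiplication.

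\section{Non-Adaptive Dictionaries}
A bipartite graph of left degree $t$ is a map $\Gamma:[u]\times[t]\to[s]$. We write $\Gamma(x)$ and $\Gamma(S)$ for the neighbors of a key and of a set of keys. A set $A$ of cells \emph{resolves} the queries in $R(A)=\{x:\Gamma(x)\subseteq A\}$.

\begin{definition}
The graph $\Gamma$ is a $(\le n,a)$-expander if $|\Gamma(S)|\ge a|S|$ whenever $|S|\le n$. For $a=1$ it is called $(\le n)$-non-contractive.
\end{definition}

\begin{lemma}[{\cite[Lemmas 1 and 2]{LPPPYZ}}]\label{lem:hall}
If $\Gamma$ is $(\le n)$-non-contractive, then any $n$ pairs can be placed in distinct cells so that the pair with key $x$ lies in $\Gamma(x)$. A query is answered by scanning these cells. For $s\ge2n$, such a graph exists with $t=O(1+\lg(u/n)/\lg(s/n))$.
\end{lemma}

We begin the proof of Theorem~\ref{thm:upper} with some reductions. Reading an entire optimal encoding takes $O(n)$ probes. This gives the first term of the minimum and lets us assume that $n$ is large. By grouping a constant number of cells into one, we may assume that $w$ is even, $w\ge10\lg u$ and $s\ge s_0+2$. For large $C$, the grouping changes $t$ and $s/s_0-1$ only by constant factors. Now $s_0\le n/5$. Lemma~\ref{lem:hall} handles $s\ge2n$, so assume $s<2n$.

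\head{Dictionary from Random Decoders.}
We use $m\le n/2$ main cells and one header cell. Each query applies a fixed, randomly chosen function to the cells it reads, and the encoder searches for a memory state that makes all answers correct. Random local decoders have been used in lossy compression~\cite{CMZ}. Here they must be exact on every input, including inputs whose keys avoid some of the cells. The encoder will mark such cells. A mark tells every query reading it that its key is probably absent, and this information pays for the lost space.

A main cell is \emph{marked} if its first $w/2$ bits are zero. A \emph{model} consists of a set $Z\subseteq[m]$ of cells to be marked and two fractions $p_0,p_1\in[0,1]$ with denominators at most $u$. Let $p_x=p_1$ if $\Gamma(x)$ meets $Z$, and $p_x=p_0$ otherwise. Let $\pi_x$ be the distribution that gives probability $p_x/u$ to each value and $1-p_x$ to \textit{Nil}. For a given input, define
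\[
c_x=-\lg\pi_x(\text{correct answer to }x),\qquad c(U)=\sum_{x\in U}c_x,\qquad
\capa(A)=w|A|-\tfrac w2|A\cap Z|.
\]
Every finite cost $c_x$ lies in $[0,2\lg u]$, and every stored key costs at least $\lg u$. The following sum compares the information that each set of cells must deliver with its capacity:
\[
\Phi=\sum_{A\subseteq[m]}2^{c(R(A))-\capa(A)}.
\]

\begin{lemma}\label{lem:decoder}
Let $\Gamma:[u]\times[t]\to[m]$. If every input has a model with $\Phi\le u^3$, then there is a non-adaptive dictionary with $m+1$ cells and $t+1$ probes.
\end{lemma}
\begin{proof}
\textit{Construction.} The header holds $p_0$, $p_1$ and a number $\sigma\in[2u^5]$. This takes $9\lg u+O(1)\le w$ bits. The contents of the header and of $\Gamma(x)$ determine $\pi_x$. For every $x$ and every possible content of these cells, draw an answer independently from $\pi_x$.

\textit{Querying.} Read the header and $\Gamma(x)$, and return the answer drawn for their contents.

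\textit{Analysis.} Fix an input, its model and $\sigma$. Consider the states of the main cells whose marked set is $Z$. Cell $i$ has $Q_i=2^{w/2}$ possible contents if $i\in Z$, and $Q_i=2^w-2^{w/2}$ otherwise. Since $(1-2^{-w/2})^m\ge1/2$, we have $\prod_{i\in A}Q_i\ge2^{\capa(A)-1}$ for all $A$.

Let $Q=\prod_iQ_i$, and let $W$ count the states in which all $u$ answers are correct. Then $\mathbb E W=Q2^{-c([u])}$. At most $Q^22^{1-\capa(A)}$ ordered pairs of states agree on exactly the cells in $A$. Such a pair uses the same random answer for queries in $R(A)$, and independent answers for all other queries. Both states are therefore correct with probability $2^{-2c([u])+c(R(A))}$. Hence $\mathbb E W^2\le2\Phi(\mathbb E W)^2$, and Cauchy--Schwarz gives $\Pr[W>0]\ge1/(2u^3)$.

Different values of $\sigma$ use independent answers, so all of them fail with probability at most $e^{-u^2}$. There are $2^{\OPT}<e^{u^2}$ inputs, so some choice of answers serves every input.
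\end{proof}

\head{Choosing the Graph.}
We need two properties of a random graph.

\begin{lemma}\label{lem:graph}
Let $3\le m\le n/2$, $k=\lceil n/2\rceil$, $0<\delta<1$ and $t\ge2+\delta^{-1}\ln(4e^2u/m)$. There is a graph $\Gamma:[u]\times[t]\to[m]$ such that
\begin{enumerate}
\item[(i)] $|R(A)|\le|A|$ whenever $|A|\le(1-\delta)m$;
\item[(ii)] $\binom{|R([m]\setminus Z)|}{k}\big/\binom uk\le(m^22^{-t})^{|Z|}$ for every $Z\subseteq[m]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose all neighbors uniformly and independently. Property (i) fails with probability at most
\[
\sum_{1\le a\le(1-\delta)m}\binom ma\binom u{a+1}\left(\frac am\right)^{t(a+1)}
\le\sum_{1\le a\le(1-\delta)m}\left(\frac{e^2u}{m}\left(\frac am\right)^{t-2}\right)^{a+1}
\le\sum_{a\ge1}4^{-a-1}=\frac1{12}.
\]
For $|Z|=z$, the left side of (ii) has expectation $(1-z/m)^{tk}\le2^{-tz}$. By Markov's inequality, (ii) fails for some $Z$ with probability at most $\sum_{z\ge1}m^zm^{-2z}\le1/2$.
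\end{proof}

Call $A$ \emph{large} if $|A|>(1-\delta)m$. If all costs are finite and $A$ is not large, then (i) gives $c(R(A))-\capa(A)\le-|A|\lg u$. These sets contribute at most $(1+1/u)^m\le e$ to $\Phi$, so it remains to bound the contribution of the large sets. We use the standard inequality $NH(a/N)\le\lg\binom Na+\lg(N+1)$ for the binary entropy $H$.

\begin{lemma}\label{lem:eps}
If $m=(1+\eps)s_0$ with $1/\lg u\le\eps\le1$, then $m+1$ cells and $O(\lg(u/n)/\eps)$ probes suffice.
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem:graph} with $\delta=\eps/4$, and the model $Z=\emptyset$, $p_0=p_1=n/u$. Then $c([u])\le\OPT+\lg(u+1)$. A large set has capacity at least $(1+\eps/2)\OPT\ge\OPT+m$. The at most $2^m$ large sets thus contribute at most $u+1$ in total, and Lemma~\ref{lem:decoder} applies.
\end{proof}

\begin{lemma}\label{lem:zero}
If $m=\lceil s_0\rceil$, then $m+1$ cells and $O(\lg u)$ probes suffice.
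\end{lemma}
\begin{proof}
Let $\beta=\lceil2w/\lg u\rceil$ and $\delta=1/(2\beta)$. Take the graph of Lemma~\ref{lem:graph} with $t=O(\lg u)$ and $t\ge(\beta+2)\lg u+2w$. Note that $m\le n/4$.

Fix an input. For a set $B$ of cells, let $N(B)$ count the stored keys with a neighbor in $B$. Let $Z$ be a largest set with $|Z|\le2\delta m$ and $N(Z)\le\beta|Z|$. Write $z=|Z|$, $n'=N(Z)$ and $\rho=|R([m]\setminus Z)|$. Then $n'\le m$, so $\rho\ge n-n'\ge3n/4>m$. By (i) this forces $z<\delta m$. The maximality of $Z$ now gives
\begin{equation}\label{eq:touch}
N(B)\ge\beta|B|\qquad\text{for all }B\subseteq[m]\setminus Z\text{ with }|B|\le\delta m.
\end{equation}

Use the model $Z$, $p_0=(n-n')/\rho$, $p_1=n'/(u-\rho)$, with $p_1=0$ if $\rho=u$. All costs are finite, and
\[
c([u])\le\lg\left(\binom{\rho}{n-n'}\binom{u-\rho}{n'}\right)+n\lg u+2\lg(u+1).
\]
We have $\binom{u-\rho}{n'}\le\binom{u-n+n'}{n'}=\binom un\binom n{n'}/\binom u{n-n'}$. Also, $\binom\rho i/\binom ui$ is non-increasing in $i$, and $n-n'\ge k$. Together with (ii), this gives
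\[
\binom{\rho}{n-n'}\binom{u-\rho}{n'}\le\binom un\,n^{\beta z}(m^22^{-t})^z\le\binom un2^{-2wz}.
\]
Therefore $c([u])\le wm-2wz+2\lg(u+1)$.

Let $A$ be large and put $B=[m]\setminus(A\cup Z)$. By~\eqref{eq:touch}, at least $\beta|B|$ stored keys lie outside $R(A)$, so $c(R(A))\le c([u])-2w|B|$. Moreover $\capa(A)\ge w(m-z-|B|)$. Thus
\[
c(R(A))-\capa(A)\le2\lg(u+1)-w(z+|B|)\le2\lg(u+1)-w(m-|A|).
\]
The large sets contribute at most $(u+1)^2(1+2^{-w})^m\le e(u+1)^2$, and Lemma~\ref{lem:decoder} applies.
\end{proof}

To finish, set $m=\min\{s-1,\lfloor2s_0\rfloor\}$ and $\eps=m/s_0-1$. Since $s_0+2\le s<2n$, we have $\eps=\Theta(\lg(s/s_0))$. Use Lemma~\ref{lem:eps} if $\lg(u/n)/\eps\le\lg u$, and Lemma~\ref{lem:zero} otherwise. This proves Theorem~\ref{thm:upper}.

\section{Expanders in the Word-RAM}
Theorem~\ref{thm:ram} follows from Lemma~\ref{lem:hall} and the next lemma.

\begin{lemma}\label{lem:ramexp}
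For $2n\le s\le u$, one can sample in expected time $O(s)+\poly(\lg u)$ a table of $O(s)$ words describing a graph on $[u]$ with $O(s)$ right vertices. Each key has $t=O(\min\{n,\lg(u/n)/\lg(s/n)\})$ distinct neighbors, computable in total time $O(t)$. With probability at least $1-1/s$, the graph is a $(\le n,5)$-expander.
\end{lemma}

Like~\cite{CPT}, we pass back and forth between expansion and independence. Their $O(c\lg c)$ construction recurses on both halves of the key. We compress the key and recurse only once, in the manner of Spielman's codes~\cite{Spielman}. The compression has collisions, but we show that a set with many collisions must be spread over many table entries. The use of union bounds over tabulation to obtain expansion goes back to Thorup~\cite{Thorup}.

\head{Parameters.}
Let $D$ be a power of $8$, larger than a suitable absolute constant, with $\lg D=\Theta(\lg(s/n))$ and $nD^{1001}=O(s)$. Put $r=\lceil\lg(u/n)/\lg D\rceil$. If $r\ge n$, the complete graph with $5n$ right vertices proves the lemma, so assume $r<n$. Let $K=\lceil n/r\rceil$, and let $M$ be a perfect square in $[KD,4KD]$. Define $U_j=[M]\times[D]^j$, identified with $[MD^j]$. Then
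\[
u\le KrD^r\le|U_{2r}|,\qquad rM=O(s),\qquad |U_{1000}|=O(s).
\]
Fix a prime $P$ with $|U_{200r}|\le P\le u^{O(1)}$. It can be found in expected $\poly(\lg u)$ time.

The Gabber--Galil graph on $M$ vertices is $8$-regular, and its nontrivial eigenvalues have absolute value at most $5\sqrt2$ (see~\cite[Section 8]{HLW}). Let $G$ be its $D$-regular power, stored in $MD=O(s)$ words. The transition matrix $\mathbf A$ of $G$ has nontrivial eigenvalues of absolute value at most $D^{-1/17}$. If $\Pi,\Pi'$ project onto sets of at most $K$ vertices, then
\begin{equation}\label{eq:walk}
\|\Pi\mathbf A^i\Pi'\|\le K/M+D^{-1/17}\le D^{-1/20}\qquad(i\ge1).
\end{equation}

\head{Filters.}
A \emph{layered graph} on $U_j$ is a list of maps $\Gamma_i:U_j\to[M]$. The cells of a key $x$ are the pairs $(i,\Gamma_i(x))$. We put $\wid(S)=\max_i|\Gamma_i(S)|$.

\begin{definition}
A layered graph on $U_j$ is a $(\Lambda,b)$-filter if the following holds for each integer $1\le m\le K$. There are at most $(|U_j|/m)^{bm}$ sets, called containers, of size at most $\Lambda m$ each, such that every set of width at most $m$ lies in a container.
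\end{definition}

An element of $U_j$ describes a walk $v_0,\dots,v_j$ in $G$. Let $W_j$ be the layered graph whose $i$th layer outputs $v_i$.

\begin{lemma}\label{lem:walk}
$W_j$ is a $(D^{0.95j},2)$-filter, and its containers for $m$ have width at most $m$.
\end{lemma}
\begin{proof}
For a set of width at most $m$, let $T_i$ be its image in layer $i$. Its container consists of all walks with $v_i\in T_i$ for every $i$. By~\eqref{eq:walk}, there are at most $mD^jD^{-j/20}$ such walks. There are at most $(eM/m)^m$ choices for $T_0$. Each later $T_i$ lies among the at most $Dm$ neighbors of $T_{i-1}$, so it has at most $(eD)^m$ choices. The product is at most $(|U_j|/m)^{2m}$.
\end{proof}

A \emph{$\kappa$-tabulation} on a layered graph stores in each cell an independent random polynomial over $\F_P$ of degree less than $\kappa$. Its value $\tau(x)$ is the sum of the polynomials in the cells of $x$, evaluated at $x$. Call $x$ \emph{fresh} for a set $E\not\ni x$ if some cell of $x$ belongs to fewer than $\kappa$ keys of $E$. By interpolation, $\tau(x)$ is then uniform and independent of the values of $\tau$ on $E$.

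\begin{lemma}\label{lem:compress}
For integers $b\ge1$ and $g\ge2$ there is a constant $\kappa$ with the following property. Take a $(\Lambda,b)$-filter on $U_j$ and $j'\le j\le 2r$ with
\[
\Lambda^g\le D^{(g-1)j'-j/10}.
\]
Let $\tau$ be a $\kappa$-tabulation on it, and put $f(x)=\tau(x)\bmod|U_{j'}|$. With probability at least $1-|U_j|^{-20}$, every set $S$ of width at most $K$ satisfies
\[
|S|\le\bigl(1+(g-2)\lceil\lg\Lambda\rceil\bigr)|f(S)|+\kappa\cdot\wid(S).
\]
\end{lemma}
\begin{proof}
Let $C'=10(b+21)$ and $\kappa=g+2gC'$. A \emph{chain} is a sequence of distinct keys, divided into consecutive groups of $g$, in which every key except the first of each group is fresh for all keys before it. The chain \emph{collides} if $f$ is constant on each group. A fixed chain of $N$ groups collides with probability at most $(2/|U_{j'}|)^{(g-1)N}$.

Fix $m\le K$ and put $N=C'm$ and $\rho=|U_j|/m$. Whether a chain collides does not depend on the order of its groups. A container holds at most $(\Lambda m)^{gN}/N!\le(e\Lambda^gm^{g-1})^N$ unordered collections of $N$ groups. So a colliding chain of $N$ groups and width at most $m$ exists with probability at most
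\[
\rho^{bm}\left(e\Lambda^gD^{-(g-1)j'}(2m/M)^{g-1}\right)^N
\le\rho^{bm}\left(2eD^{-j/10}m/M\right)^N
\le\rho^{bm-N/10}\le|U_j|^{-21}.
\]
Here we used $m/M\le1/D$ and $\rho^m\ge|U_j|$. Take a union bound over $m$, and assume from now on that no such chain exists.

Let $S$ have width $m\ge1$, and let $E\subseteq S$ be a colliding chain that cannot be extended within $S$. Then $|E|<gC'm$. Call a cell \emph{full} if it belongs to at least $\kappa-g=2gC'$ keys of $E$. Each layer has at most $m/2$ full cells. Let $S'$ consist of the keys of $S\setminus E$ whose cells are all full, so that $\wid(S')\le m/2$.

A key of $S\setminus(E\cup S')$ stays fresh when $g$ further keys are added to $E$. Since $E$ cannot be extended, a fiber of $f$ contains at most $g-1$ such keys. If the fiber meets $S'$, it contains at most $g-2$, because a key of $S'$ could start the next group. Hence
\[
|S|-|f(S)|\le gC'm+(g-2)|f(S)|+|S'|-|f(S')|.
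\]
Apply this step $\lceil\lg\Lambda\rceil$ times. The widths halve, so the first terms sum to at most $2gC'm$. The final set has width at most $m/\Lambda$ and hence at most $m$ keys. The claim follows since $2gC'+1\le\kappa$.
\end{proof}

We apply Lemma~\ref{lem:compress} twice. With large $g$, it improves the filter $W_j$. The improved filter then permits $g=2$, for which the coefficient of $|f(S)|$ is one.

\begin{lemma}\label{lem:filter}
For $1000\le j\le2r$, one can sample a layered graph on $U_j$ with $O(j)$ layers, stored in $O(jM)$ words besides $G$ and evaluated in $O(j)$ time, that is a $(D^{j/5},O(1))$-filter with probability $1-O(|U_j|^{-2})$.
\end{lemma}
\begin{proof}
Put $j_1=j$ and $j_{i+1}=\lceil0.98j_i\rceil$, and stop at the first $\ell$ with $j_\ell\le j/10$. For $i<\ell$ we have $j_i>100$ and so $j_{i+1}\le0.99j_i$. Thus $\ell=O(1)$. For $i<\ell$, apply Lemma~\ref{lem:compress} to $W_{j_i}$ with $g=40$ to get $f_i:U_{j_i}\to U_{j_{i+1}}$. Its hypothesis holds because $40\cdot0.95\le39\cdot0.98-0.1$. Each application fails with probability at most $|U_{j_i}|^{-20}\le|U_j|^{-2}$.

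For a key $x$, let $x_1=x$ and $x_{i+1}=f_i(x_i)$. The new graph consists of the layers of $W_{j_i}$ evaluated at $x_i$, for all $i\le\ell$. Its containers are the sets $S=\{x:x_i\in C_i\text{ for all }i\}$, where $C_i$ is a container of $W_{j_i}$. There are at most $(|U_j|/m)^{2\ell m}$ of them.

The set $S_i=\{x_i:x\in S\}$ has width at most $m$ in $W_{j_i}$. So $|S_i|\le O(j\lg D)|S_{i+1}|+O(m)$ for $i<\ell$, and $|S_\ell|\le D^{j/10}m$. For large $D$ this gives $|S|\le O(j\lg D)^\ell D^{j/10}m\le D^{j/5}m$.
\end{proof}

\head{From Filters to Independence.}
We define $K$-wise independent functions $h_j:U_j\to\F_P$ by recursion, starting from $j=2r$.

\textit{Construction.} If $|U_j|\le\max\{s,|U_{1000}|\}$, store a fully random function. Otherwise take the filter of Lemma~\ref{lem:filter}, and apply Lemma~\ref{lem:compress} to it with $g=2$ and $j'=\lceil j/2\rceil$. This gives $f:U_j\to U_{j'}$ with
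\begin{equation}\label{eq:pair}
|S|\le|f(S)|+\kappa\cdot\wid(S)\qquad\text{whenever }|S|\le K.
\end{equation}
Draw a new $2\kappa$-tabulation $\tau'$ on the same filter.

\textit{Querying.} Return $h_j(x)=\tau'(x)+h_{j'}(f(x))$.

\textit{Analysis.} The costs of the levels form geometric series. So $h_{2r}$ takes $O(r)$ time and $O(rM+s)=O(s)$ space. Some filter or map $f$ fails with probability $O(1/(sD))\le1/(2s)$. Fix successful choices, leaving only the tabulations $\tau'$ and the bottom table random.

Assume inductively that $h_{j'}$ is $K$-wise independent, and let $1\le|S|\le K$. It suffices to find $x\in S$ such that $h_j(x)$ is uniform and independent of the values on $S\setminus\{x\}$. If some $x$ is the only key of $S$ in its fiber of $f$, the term $h_{j'}(f(x))$ ensures this. Otherwise $|f(S)|\le|S|/2$, and~\eqref{eq:pair} gives $\wid(S)\ge|S|/(2\kappa)$. Some cell then belongs to between $1$ and $2\kappa$ keys of $S$. Any of these keys is fresh for the rest of $S$ with respect to $\tau'$.

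\head{From Independence to Expansion.}
The independence $K$ is about $r$ times smaller than $n$. We recover this factor by making sets of size $K$ expand by $\Omega(r)$.

\begin{proof}[Proof of Lemma~\ref{lem:ramexp}]
Let $J=200r$. Draw four independent copies of $h_{2r}$ with the same filters and maps $f$. Reduce their values at $x$ modulo $|U_{J-1}|$ to obtain four walks of $J$ vertices each. The neighbors of $x$ are the $4J$ triples (copy, position, vertex). There are $4JM=O(s)$ right vertices.

Fix a set $S$ of $m\le K$ keys, and reveal its $4m$ independent walks in order. Call a walk \emph{stale} if at least $J/2$ of its triples have appeared before. Each walk has at most twice its probability under the uniform distribution. By~\eqref{eq:walk}, the conditional probability of being stale is therefore at most
\[
2\cdot2^J\cdot\frac mM\,D^{-(J/2-1)/20}\le\frac mM D^{-3r}\le\frac m{Du}.
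\]
If $|\Gamma(S)|<Jm$, then at least $2m$ walks are stale. This happens for some $S$ with probability at most
\[
\sum_{m=1}^K\binom um2^{4m}\left(\frac m{Du}\right)^{2m}
\le\sum_{m=1}^K\left(\frac{16em}{D^2u}\right)^m\le\frac1{2u}.
\]
Otherwise sets of at most $K$ keys expand by a factor $J$, and larger sets have at least $JK\ge200n$ neighbors.
\end{proof}

\section{Explicit Expanders}
By Lemma~\ref{lem:hall}, Theorem~\ref{thm:explicit} reduces to constructing an explicit non-contractive expander. Assume $\eps\le1$, and put $\eta=\eps/10$ and $k=\lceil\lg n\rceil$. We view keys as strings of $\ell=\lceil ck\rceil$ bits. Constants may depend on $c$ and $\eps$, and $k$ is large.

We derive a seed from the key itself and use it to hash prefixes of the key. This works for a prefix shared by many keys, since those keys produce many different seeds. Trying all the ways to cut a source into a prefix and a seed is an idea from disperser constructions~\cite{TaShma}. We save degree by using one seed for prefixes at all scales.

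We use two known results. The first is the incidence theorem of Bourgain, Katz and Tao~\cite{BKT}. For $N\le q^{1.9}$ it is stated for these fields in~\cite{Zuckerman}. For larger $N$ it follows from Vinh's bound $N^2/q+N\sqrt q$~\cite{Vinh}.

\begin{theorem}\label{thm:inc}
For every $\eta>0$ there is $0<\alpha<1/10$ such that the following holds. If $q=2^a$ with $a$ prime and $N\le q^{2(1-\eta)}$, then at most $N$ points and at most $N$ lines in $\F_q^2$ have $O(N^{3/2-2\alpha})$ incidences.
\end{theorem}

\begin{theorem}[\cite{GUV}]\label{thm:guv}
For $q=2^\lambda$ and positive integers $a,h,\mu$, there is a map $H:\F_q^a\times\F_q\to\F_q^\mu$, computable in time $\poly(a,\lambda,\mu,\lg h)$, such that $(z,y)\mapsto(y,H(z,y))$ is a $(\le h^\mu,\,q-ah\mu)$-expander.
\end{theorem}

\begin{lemma}\label{lem:bad}
For every $X\subseteq\F_q^a$ with $|X|\le h^\mu$, there are \emph{bad sets} $B_z\subseteq\F_q$, $z\in X$, of size at most $2ah\mu$, such that $H(z,y)\ne H(z',y)$ for all distinct $z,z'\in X$ and $y\notin B_z\cup B_{z'}$.
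\end{lemma}
\begin{proof}
For a given $y$, at most $2(|X|-|H(X,y)|)$ elements of $X$ take part in a collision. By Theorem~\ref{thm:guv}, the sum of this over $y$ is at most $2ah\mu|X|$. So some $z$ collides for at most $2ah\mu$ values of $y$. Let these form $B_z$, remove $z$, and repeat.
\end{proof}

\head{The Seed.}
We iterate a variant of Zuckerman's point-line condenser~\cite{Zuckerman} that has many outputs instead of two. Put
\[
E=\left\lceil\sqrt{\lg k/\lg\lg k}\right\rceil,\qquad d=\lceil\lg^2k\rceil,\qquad \gamma=(3/2-\alpha)^E.
\]

\begin{lemma}\label{lem:seed}
There is an explicit family $\mathcal C$ of $d^E$ maps from $\ell$ bits to $\lambda=(2/3+o(1))^E\ell$ bits with the following property. If $\lg k\le b\le(1-\eta)\lambda$ and $|B|\le2^b$, then all but at most $2^{\gamma b}$ keys $x$ satisfy $\Pr_{C\in\mathcal C}[C(x)\in B]\le E/d$.
\end{lemma}
\begin{proof}
A map in $\mathcal C$ consists of $E$ stages. A stage with input length $\ell'$ pads its input to a triple $(x_1,x_2,x_3)$ over $\F_{2^a}$, where $a$ is the least prime that is at least $\ell'/3$. It picks $i$ from a fixed set of $d$ field elements and outputs
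\[
(x_2+ix_1,\ x_3+ix_1x_2).
\]
All lengths are $k^{1-o(1)}$, so by the prime number theorem each stage multiplies the length by $2/3+o(1)$.

The outputs $(\xi,\zeta)$ and $(\xi',\zeta')$ for two choices $i\ne j$ determine the input. In characteristic two they satisfy
\[
\zeta+\frac{j\xi^2}{i+j}=\xi'\xi+\left(\zeta'+\frac{i\xi'^2}{i+j}\right).
\]
This is an incidence between a point encoding $(\xi,\zeta)$ and a line encoding $(\xi',\zeta')$. Consider a set of at most $N$ outputs, where $k\le N\le2^{2a(1-\eta)}$. By Theorem~\ref{thm:inc}, at most $O(d^2N^{3/2-2\alpha})\le N^{3/2-\alpha}$ inputs have two or more choices leading into it.

Start from $B$ and pull it back through the stages in this way. Each step multiplies our bound on the logarithm of its size by $3/2-\alpha$, and the length by $3/2-o(1)$. So the condition on $N$ continues to hold, and we end with at most $2^{\gamma b}$ keys. Any other key enters the pulled-back sets for the first time at a given stage with probability at most $1/d$.
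\end{proof}

The gain from the incidence theorem is that $\gamma\lambda\le2^{-\Omega(E)}k$.

\head{The Scales.}
Let $k_0=k$, $\mu_1=\lceil(1+3\eta)k/\lambda\rceil$, and $\mu_i=\lceil k/(\lambda\lg k)\rceil$ for $i\ge2$. Define
\[
b_i=\lceil k_{i-1}/\mu_i\rceil+3\lg k,\qquad k_i=2\gamma b_i.
\]
Since $\lg\lg k=o(E)$, we have $k_i\le2^{-\Omega(E)}k_{i-1}+2^{O(E)}$. Hence $k_T=2^{O(E)}$ for some $T=O(\lg k/E)$. Moreover $b_1\le(1-\eta)\lambda$ and $b_i=o(\lambda)$ for $i\ge2$, so Lemma~\ref{lem:seed} applies to every $b_i$.

Let $H_i$ be the map of Theorem~\ref{thm:guv} with $q=2^\lambda$, $a=\lceil\ell/\lambda\rceil$, $\mu=\mu_i$ and $h=2^{\lceil k_{i-1}/\mu_i\rceil}$. On a set of at most $2^{k_{i-1}}$ strings, its bad sets have size at most $k^3h=2^{b_i}$.

Let $H'$ be the map with $h=2$, $\mu'=\lceil k_T\rceil$, $\lambda'=\lfloor\eta k/\mu'\rfloor$ and $a'=\lceil\ell/\lambda'\rceil=O(\mu')$. Fix a set $Y\subseteq\F_{2^{\lambda'}}$ of size $16a'\mu'=2^{O(E)}$. On a set of at most $2^{k_T}$ strings, the bad sets of $H'$ have size at most $|Y|/4$.

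\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
\textit{Construction.} Cut each key into $r=\lceil cT/\eta\rceil$ blocks $x_1,\dots,x_r$ of nearly equal length. Write $x_{<j}$ and $x_{\le j}$ for prefixes made of whole blocks, padded with zeros when hashed. A \emph{pattern} is a sequence $0=j_0\le j_1\le\dots\le j_T\le r$. Its index $i$ is \emph{active} if $j_i>j_{i-1}$.

A key $x$ has one neighbor for every pattern, every $C\in\mathcal C$ and every $y\in Y$. This neighbor records these three choices together with
\[
C(x),\qquad\bigl(H_i(x_{<j_i},C(x)),\ x_{j_i}\bigr)\text{ for each active }i,\qquad H'(x,y).
\]
The degree is $\binom{r+T}{T}d^E|Y|=2^{O(\sqrt{\lg k\lg\lg k})}$. The value of $H_1$ takes $(1+3\eta+o(1))k$ bits. The recorded blocks take at most $(\eta+o(1))k$ bits, and the value of $H'$ at most $\eta k$. Everything else takes $o(k)$ bits. So there are at most $n^{1+\eps}/2$ right vertices.

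\textit{Analysis.} Let $|S|\le n$, and let $S_z$ be the set of keys of $S$ with prefix $z$. Assign a pattern to each $x\in S$ by letting $j_i$ be the least $j\ge j_{i-1}$ with $|S_{x_{\le j}}|\le2^{k_i}$.

Suppose $i$ is active for $x$, and put $z=x_{<j_i}$. Then $|S_z|>2^{k_i}$. The keys of $S_{x_{\le j_{i-1}}}$ have at most $2^{k_{i-1}}$ prefixes of $j_i-1$ blocks. Apply Lemma~\ref{lem:bad} to $H_i$ and these prefixes, and let $B_{i,z}$ be the bad set of $z$. It depends only on $i$ and $z$, because all keys of $S_z$ have the same $j_1,\dots,j_{i-1}$. Similarly, let $B'_x$ be the bad set of $x$ for $H'$ on $S_{x_{\le j_T}}$. Call $x$ \emph{good} for $(C,y)$ if $y\notin B'_x$ and $C(x)\notin B_{i,x_{<j_i}}$ for every active $i$.

For each $i$, at most $r|S|2^{-k_i}$ prefixes have $|S_z|>2^{k_i}$. For each set $B_{i,z}$, Lemma~\ref{lem:seed} has at most $2^{k_i/2}$ exceptional keys. Since $k_i/2\ge3\lg k$, there are at most $Tr|S|/k^3=o(|S|)$ exceptional keys in total. Every other key is good for a random $(C,y)$ with probability at least $3/4-TE/d=3/4-o(1)$. So some $(C,y)$ makes at least half of $S$ good.

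Send each good key to the neighbor given by its own pattern and this $(C,y)$. Suppose $x$ and $x'$ receive the same neighbor. Then they have the same pattern and $C(x)=C(x')$. If they agree on their first $j_{i-1}$ blocks and $i$ is active, then Lemma~\ref{lem:bad} gives $x_{<j_i}=x'_{<j_i}$, and block $j_i$ is recorded in the neighbor. By induction they agree on their first $j_T$ blocks, and Lemma~\ref{lem:bad} for $H'$ gives $x=x'$.

Thus $|\Gamma(S)|\ge|S|/2$. Replacing each right vertex by two copies makes the graph $(\le n)$-non-contractive.
\end{proof}

\section{Hashing}
Larsen et al.~\cite{LPPPYZ} turn an expander into an $n$-wise independent function by putting a random weight on each of its $ut$ edges. These weights are too many to store. We follow their argument, but derive all weights from one random field element per right vertex.

\begin{lemma}\label{lem:cauchy}
Let $\Gamma$ be a $(\le n,5)$-expander on $[u]\subseteq\F_p$. For each right vertex $y$, draw $\alpha_y$ uniformly and independently from $\F_{p^2}\setminus\F_p$. Define $A_{x,y}=1/(x-\alpha_y)$ if $y\in\Gamma(x)$, and $A_{x,y}=0$ otherwise. With probability at least $1-1/p$, any $n$ rows of $A$ are linearly independent over $\F_{p^2}$.
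\end{lemma}
\begin{proof}
Fix $\beta\in\F_{p^2}^u$ with support $S$ of size $m$, where $1\le m\le n$. For $y\in\Gamma(S)$,
\[
(\beta A)_y=\sum_{x\in S:\ y\in\Gamma(x)}\frac{\beta_x}{x-\alpha_y}.
\]
This is a nonzero rational function of $\alpha_y$, because its poles are distinct. It has at most $m-1\le p-1$ zeros, so it vanishes with probability at most $1/p$. These events are independent for different $y$. Hence $\Pr[\beta A=0]\le p^{-5m}$. At most $u^mp^{2m}\le p^{3m}$ vectors have support size $m$, and $\sum_{m\ge1}p^{-2m}\le1/p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hash}]
\textit{Construction.} The family is described by the table of Lemma~\ref{lem:ramexp}, a quadratic polynomial defining $\F_{p^2}$, and the elements $\alpha_y$. To draw a function, store an independent uniform $z_y\in\F_{p^2}$ for each right vertex.

\textit{Querying.} Start from $(a,b)=(0,1)$. For each $y\in\Gamma(x)$, replace $(a,b)$ by
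\[
\bigl(a(x-\alpha_y)+bz_y,\ b(x-\alpha_y)\bigr).
\]
Return the first of the two $\F_p$-coordinates of $a$. This takes $O(t)$ time and needs no field inversions.

\textit{Analysis.} At the end, $a=b\cdot(Az)_x$, where $b=\prod_{y\in\Gamma(x)}(x-\alpha_y)$ is nonzero and does not depend on $z$. By Lemmas~\ref{lem:ramexp} and~\ref{lem:cauchy}, with probability at least $1-2/s$ any $n$ rows of $A$ are linearly independent. In that case the values $a$ for any $n$ distinct keys are independent and uniform, and so are their first coordinates.
\end{proof}

\section{Lower Bound for Non-Adaptive Dictionaries}
We use cell sampling~\cite{PTW}, with the observation from~\cite{LPPPYZ} that the sample can be chosen before the input. Our argument differs in two ways. It counts the stored values as well as the keys, and it samples almost all of the memory when the redundancy is small.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
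Clearly $t\ge1$. We may assume $s_0\ge4$ and $t\le s_0/8$, since otherwise $t=\Omega(n)$. Put
\[
L=\lg(u/n),\qquad d=\min\{s-s_0,\ s_0/2\},\qquad q=\lfloor s_0-d\rfloor.
\]
Then $d\ge1$, $q\ge s_0/4\ge2t$ and $s_0-q\le2d$. So $s_0/q\le1+8d/s_0\le(s/s_0)^8$, and
\[
\frac{s-t}{q-t}\le1+2\,\frac{s-q}{q}\le(s/q)^2\le(s/s_0)^{18}.
\]
A random set of $q$ cells resolves a given query with probability at least $((q-t)/(s-t))^t$. Hence some set $A$ of $q$ cells resolves $\rho\ge u2^{-y}$ queries, where $y=18t\lg(s/s_0)$.

If $y>L/2$, then $t=\Omega(L/\lg(s/s_0))$ and we are done. Otherwise $\rho\ge\sqrt{un}\ge\sqrt2\,n$, so $\rho-n\ge\rho/4$ and
\[
\binom un\Big/\binom\rho n\le\left(\frac{u-n}{\rho-n}\right)^n\le\left(1+4\,\frac{u-\rho}{\rho}\right)^n\le(u/\rho)^{4n}\le2^{4ny}.
\]
Two different inputs whose keys are all resolved by $A$ must differ in the contents of $A$. Therefore
\[
qw\ge\lg\binom\rho n+n\lg u\ge s_0w-4ny,
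\]
which gives $y\ge dw/(4n)\ge(d/s_0)(\lg u)/4$. If $d=s_0/2$, then $y\ge L/8$, and again $t=\Omega(L/\lg(s/s_0))$. If $d=s-s_0$, then $d/s_0\ge\ln(s/s_0)$, and $t=\Omega(\lg u)$.
\end{proof}

\section{Conclusion and Open Problems}
Theorems~\ref{thm:upper} and~\ref{thm:lower} settle the probe complexity of non-adaptive dictionaries with logarithmic word size, for all space bounds from $O(1)$ redundant words upward. Theorem~\ref{thm:hash} settles the time-space tradeoff for $n$-wise independent hashing in the word-RAM. All of these bounds hold up to constant factors, which we have not tried to keep small.

We have not constructed an explicit non-contractive expander of optimal degree, and that question from~\cite{LPPPYZ} remains open. Our optimal graphs need a random table, and we know no efficient way to verify it. Our explicit graphs have degree $(\lg n)^{o(1)}$ in a range where constant degree is possible, and they do not improve on~\cite{BZ} for linear space. It is also open whether the space bound of Theorem~\ref{thm:upper} can be reached with efficient encoding and decoding.

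\end{document}
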